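\documentclass[12pt,reqno]{amsart}
\usepackage{mathtools,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage[margin=22mm]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}
\setlist[enumerate,1]{label=\textup{(\arabic*)},ref=\arabic*,leftmargin=*}
\setlist[enumerate,2]{label=\textup{(\alph*)},ref=\alph*}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{mtheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fd}{\mathfrak{d}}
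\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fuse}{\boxtimes}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Fusion and rigidity at all non-critical levels]{Fusion and rigidity
for weight modules over simple affine vertex operator algebras of arbitrary
rank and non-critical level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all simple Lie algebras and non-critical levels for which the
weight modules over the simple affine vertex operator algebra form a tensor
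category under fusion, and we prove that this category is then always ribbon.
Besides the known cases (integrable levels, and admissible levels of
\(\fsl(2)\)), the list consists of \(\fsl(3)\) at \(k\in-\frac32+\ZZ_{\ge0}\),
\(\fsp(2n)\) at \(k\in-\frac12+\ZZ_{\ge0}\), and \(\fsl(n)\), \(n\ge3\), at
\(k=-1\). In all other cases fusion products fail to exist or fail to be
associative. The admissible cases follow from a general criterion on Zhu's
\(C_2\)-algebra. It also yields rigid tensor categories of weight modules over
subregular \(W\)-algebras of types \(A\) and \(B\), including the
Bershadsky--Polyakov algebras.
\end{abstract}

\maketitle

\section{Introduction}

At a non-negative integral level \(k\), the simple affine vertex operator
algebra \(L_k(\fg)\) is rational and its modules form a modular tensor category
\cite{Hu}. At other levels the usual replacement for the integrable modules is
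the category \(\cW(L_k(\fg))\) of finitely generated weight modules. These are
graded by the Cartan subalgebra and by conformal weight, with
finite-dimensional homogeneous spaces. In this paper we decide, for every
\(\fg\) and every non-critical \(k\), whether this category is a rigid tensor
category. We first recall what is known.

For \(\fg=\fsl(2)\) at admissible level, Creutzig and Ridout \cite{CR} found
that the Verlinde formula gives non-negative multiplicities once it is applied
to weight modules. The abelian category was determined by Arakawa, Creutzig and
Kawasetsu \cite{ACK}, and Creutzig \cite{Cr1} constructed the tensor structure
by passing to the \(\mathcal N=2\) superconformal algebra. Nakano, Orosz
Hunziker, Ros Camacho and Wood \cite{NORW} then proved rigidity and the
conjectured fusion rules. These results were obtained independently by
Creutzig, McRae and Yang \cite{CMY3} and by Creutzig \cite{Cr2}. Most recently,
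Creutzig and Lentner \cite{CL} identified the category in terms of quantum
\(\fsl(2|1)\).

Much less is known in higher rank. For \(\fsl(3)\) at admissible levels with
denominator \(2\), Verlinde formulae were worked out in \cite{KRW,FRR}, but to
our knowledge the tensor category that they should describe has not been
constructed. At other levels \(\fsl(3)\) has modules with infinite-dimensional
homogeneous spaces \cite{ACG}, and higher rank analogues of the \(\fsl(2)\)
results are expected to hold only at special levels \cite{CKLSS}. McRae
\cite{Mc2}, building on Etingof and Penneys \cite{EP}, has recently proved a
general rigidity theorem for \(C_1\)-cofinite modules. It does not apply to
\(\cW(L_k(\fg))\) directly, because the conformal weights of a weight module
need not be bounded below and can have infinite multiplicity.

We normalise the invariant form on \(\fg\) so that long roots have norm \(2\).

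\begin{mtheorem}
Let \(\fg\) be a finite-dimensional simple complex Lie algebra and let
\(k\in\CC\), \(k\ne-h^\vee\). The following are equivalent.
\begin{enumerate}
\item Fusion products exist in \(\cW(L_k(\fg))\), and there is a natural
  isomorphism \(M\fuse(N\fuse P)\cong(M\fuse N)\fuse P\).
\item \(\cW(L_k(\fg))\) is a vertex tensor category whose objects have finite
  length, and it is ribbon with duals given by contragredients.
\item One of the following holds.
  \begin{enumerate}
  \item \(k\in\ZZ_{\ge0}\).
  \item \(\fg=\fsl(2)\) and \(k\) is admissible.
  \item \(\fg=\fsl(3)\) and \(k\in-\frac32+\ZZ_{\ge0}\).
  \item \(\fg=\fsp(2n)\), \(n\ge2\), and \(k\in-\frac12+\ZZ_{\ge0}\).
  \item \(\fg=\fsl(n)\), \(n\ge3\), and \(k=-1\).
  \end{enumerate}
\end{enumerate}
\end{mtheorem}

Case (a) is classical and case (b) is the rigidity theorem of
\cite{NORW,CMY3}. Thus that theorem extends to exactly two further families of
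fractional admissible levels, (c) and (d). At every other fractional admissible
level the weight modules do not even form a monoidal category under fusion.

Cases (b)--(d) follow from a criterion, Theorem~\ref{thm:criterion}, which
requires no classification of modules. The idea of trading weight modules for
\(C_1\)-cofinite modules over a coset of Kazama--Suzuki type is due to Creutzig
\cite{Cr1}; such cosets were studied in higher rank by Sato \cite{Sa}. Our
contribution is a general finiteness theorem for a lattice version of this
coset, after which rigidity follows from McRae's theorem. Case (e) is deduced
from known results on the singlet algebra. For the converse we show that
associativity forces certain localisations of modules to have
finite-dimensional weight spaces. The tools here are Mathieu's twisted
localisation \cite{Ma} and the complex powers of Malikov, Feigin and Fuchs
\cite{MFF}. We do not compute fusion decompositions in the new cases, so the
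formulae predicted in \cite{KRW,FRR} are not proved here.

Section~\ref{sec:algebras} fixes notation, states the criterion and records the
results that we quote. Section~\ref{sec:coset} reduces the criterion to a
finiteness statement, Proposition~\ref{prop:finite}, which is proved in
Section~\ref{sec:finite}. Section~\ref{sec:rigid} treats the affine algebras in
the above list and the subregular \(W\)-algebras. Section~\ref{sec:obstruction}
excludes all other levels and completes the proof of the Main Theorem.

\section{Algebras and categories of modules}
\label{sec:algebras}

\subsection{Weight modules and fusion products}

Our vertex operator algebras have the form \(V=\bigoplus_{n\in\ZZ_{\ge0}}V_n\)
with \(V_0=\CC\vac\) and conformal vector \(\omega\). If \(V\) is simple, then
it is self-contragredient if and only if \(L_1V_1=0\) \cite{Li1}. For
homogeneous \(v\) we write
\[
  Y(v,z)=\sum_{n\in\ZZ}v_{(n)}z^{-n-1}=\sum_{n\in\ZZ}v_nz^{-n-\wt v}.
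\]
Zhu's \(C_2\)-algebra \(R_V=V/C_2(V)\) is a graded commutative algebra under
\(u_{(-1)}v\). Its reduced spectrum is the associated variety \(X_V\).

\begin{defn}\leavevmode
\begin{enumerate}
\item A subspace \(\fh\subset V_1\) is \emph{toral} if \(h_0h'=0\) for all
  \(h,h'\in\fh\) and \(V=\bigoplus_{\alpha\in Q}V^\alpha\) is a sum of
  simultaneous eigenspaces of the \(h_0\), where \(Q\subset\fh^*\) is the
  \(\ZZ\)-span of a basis. We call the eigenvalues \emph{charges}, and define
  the form \(\kappa\) on \(\fh\) by \(h_1h'=\kappa(h,h')\vac\).
\item A \emph{weight module} is a finitely generated module
  \(M=\bigoplus_{\lambda\in\fh^*,\,\Delta\in\CC}M^\lambda_{[\Delta]}\), graded
  by charges \(\lambda\) and generalised \(L_0\)-eigenvalues \(\Delta\), such
  that \(\dim M^\lambda_{[\Delta]}<\infty\) and, for each \(\lambda\),
  \(M^\lambda_{[\Delta]}=0\) when \(\re\Delta\ll0\). The category of weight
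  modules is denoted by \(\cW(V)\). The contragredient \(M'\) is the dual with
  respect to both gradings.
\end{enumerate}
\end{defn}

For \(L_k(\fg)\) we take \(\fh\) to be the Cartan subalgebra, which recovers
the weight modules of \cite{NORW,CMY3}. A \emph{fusion product} \(M\fuse N\) in
\(\cW(V)\) is an object representing the functor that sends \(P\in\cW(V)\) to
the space of logarithmic intertwining operators of type \(\binom{P}{M\ N}\). If
fusion products exist, then the universal property shows that \(V\) is a unit
and that \(\fuse\) preserves surjections. If in addition \(V\) is simple and
self-contragredient, then for each simple \(S\) the skew-symmetric and adjoint
intertwining operators of \cite{HLZ} give a surjection \(S'\fuse S\to V\). By a
\emph{vertex tensor category} we mean a category with the braided tensor
structure of Huang, Lepowsky and Zhang \cite{HLZ}, as described in
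\cite[Sec 2]{CMY1}.

\begin{theorem}\label{thm:criterion}
Let \(V\) be a simple self-contragredient vertex operator algebra with a toral
subspace \(\fh\). Assume that \(R_V\) is finitely generated and that
\begin{enumerate}[label=\textup{(H\arabic*)}]
\item every homogeneous element of \(R_V\) of charge zero and positive
  conformal weight is nilpotent modulo \(\fh R_V\),
\item \(\omega\) is nilpotent in \(R_V\).
\end{enumerate}
Then \(\cW(V)\) is a vertex tensor category whose objects have finite length,
and it is ribbon with duals given by contragredients.
\end{theorem}

Geometrically, (H1) says that the Hamiltonian reduction of \(X_V\) by the torus
\(\Hom(Q,\CC^\times)\) is a point.

\subsection{\texorpdfstring{\(C_1\)}{C1}-cofinite modules}

For a module \(M\) over a vertex operator algebra \(A\), let \(C_1(M)\) be the
span of all \(u_{(-1)}m\) with \(\wt u>0\). It contains \(u_{(n)}m\) for all
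such \(u\) and all \(n<0\). Let \(\cC_A\) be the category of grading-restricted
generalised \(A\)-modules with \(\dim M/C_1(M)<\infty\). Its objects are
finitely generated. Let \(\Ind(\cC_A)\) be the category of generalised modules
that are unions of submodules in \(\cC_A\).

\begin{theorem}[Creutzig, McRae, Yang {\cite[Thms 1.2--1.4]{CMY1}}; Creutzig,
Kanade, McRae \cite{CKM}]\label{thm:ind}
Suppose that \(\cC_A\) is closed under contragredients. Then \(\cC_A\) and
\(\Ind(\cC_A)\) are vertex tensor categories. Let \(B\supset A\) be a vertex
operator algebra with the same conformal vector that lies in \(\Ind(\cC_A)\).
Then \(B\) is a commutative algebra in \(\Ind(\cC_A)\), and the generalised
\(B\)-modules in \(\Ind(\cC_A)\) form a vertex tensor category \(\Rep^0B\). It
is a full monoidal subcategory of the category \(\Rep B\) of all modules over
this algebra, and induction \(B\fuse-\colon\cC_A\to\Rep B\) is monoidal.
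\end{theorem}

\begin{theorem}[McRae {\cite[Thms 4.4 and 1.1]{Mc2}}]\label{thm:mcrae}\leavevmode
\begin{enumerate}
\item If \(A\) is simple and self-contragredient and \(\cC_A\) is closed under
  contragredients, then \(\cC_A\) is ribbon, with duals given by
  contragredients.
\item Let \(\cC\) be a \(\CC\)-linear abelian braided monoidal category with a
  twist and a simple unit \(\vac\). Suppose that there is an anti-equivalence
  \(D\) with \(\Hom(Y\otimes X,\vac)\cong\Hom(Y,DX)\) naturally. If
  \(\dim\Hom((DX)^{\otimes n}\otimes X^{\otimes n},\vac)<n!\) for some \(n\),
  then \(X\) is rigid with dual \(DX\).
\end{enumerate}
\end{theorem}

Part (2) is needed only in Section~\ref{sec:subregular}.

\begin{defn}
We call \(A\) \emph{tame} if every finitely generated grading-restricted
generalised \(A\)-module is \(C_1\)-cofinite and has finite length.
\end{defn}

If \(A\) is tame, then \(\cC_A\) consists exactly of the grading-restricted
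generalised modules of finite length. It is therefore abelian and closed under
contragredients.

\subsection{Symbols of modes}

We use the standard increasing filtration, as in \cite{Li4}. Let \(M\) be a
weak \(V\)-module generated by a finite-dimensional subspace \(F\). Let
\(G_pM\) be the sum of the spaces \(v^1_{n_1}\cdots v^s_{n_s}F\), where the
\(v^j\) are homogeneous and \(\sum_j\wt v^j\le p\). A mode \(v_n\) induces an
operator \(\bar v_n\) of degree \(\wt v\) on \(\gr M\), its \emph{symbol}. Let
\(\cP\) be the algebra generated by all symbols, so that \(\gr M=\cP F\), and
put \(\bar v(z)=\sum_n\bar v_nz^{-n}\).

\begin{lemma}\label{lem:symbols}
The algebra \(\cP\) is commutative, and \(\bar v_n=0\) if \(\wt v>0\) and
\(v_nF\subset F\). The map \(v\mapsto\bar v(z)\) induces an algebra
homomorphism \(R_V\to\cP((z))\). In particular, \(\cP\) is generated by the
symbols of any set of homogeneous vectors that generates \(R_V\).
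\end{lemma}

\begin{proof}
The commutator \([u_m,v_n]\) is a sum of modes of the vectors \(u_{(j)}v\),
\(j\ge0\), whose weights are less than \(\wt u+\wt v\). So symbols commute, and
a symbol vanishes as soon as it annihilates \(F=G_0M\). This gives the second
claim and shows that \(\bar v_n=0\) for \(n\gg0\). The formula for normally
ordered products shows that \(u_{(-1)}v\) maps to \(\bar u(z)\bar v(z)\). It
also shows that the modes of \(u_{(-2)}v\) raise the filtration degree by at
most \(\wt u+\wt v<\wt u_{(-2)}v\), so their symbols vanish.
\end{proof}

\section{A lattice coset realisation}
\label{sec:coset}

We first transport tensor structures from a charge zero subalgebra. The
argument is the usual one for simple current extensions \cite{CKLR,Cr1}.

Let \(B\) be a simple vertex operator algebra with a toral subspace \(\fd\),
such that \(B^p\ne0\) for all \(p\in Q\). Suppose that \(A=B^0\) is tame. By
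\cite{DLM1}, \(A\) is simple and the \(B^p\) are simple \(A\)-modules. Hence
\(B\in\Ind(\cC_A)\). Let \(\cD\) be the full subcategory of \(\Rep^0B\) of
finitely generated modules on which the zero modes of \(\fd\) act semisimply.

\begin{prop}\label{prop:transfer}\leavevmode
\begin{enumerate}
\item Every \(X\in\cD\) has finite length and its charge spaces \(X^p\) lie in
  \(\cC_A\). If its charges lie in \(p+Q\), then \(X\cong B\fuse X^p\). The
  category \(\cD\) is closed under subquotients, contragredients and the tensor
  product of \(\Rep^0B\), and so it is a vertex tensor category.
\item If \(B\) is self-contragredient, then \(\cD\) is ribbon, with duals given
  by contragredients.
\end{enumerate}
\end{prop}

\begin{proof}
By \cite[Thm 3.1]{CKLR} the \(B^q\) are simple currents, so the multiplication
maps \(B^q\fuse B^{q'}\to B^{q+q'}\) are isomorphisms. An object \(X\in\cD\) is
a finite direct sum of objects with charges in a single coset of \(Q\), so
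assume that its charges lie in \(p+Q\). Consider the action maps
\[
  f\colon B^q\fuse X^p\to X^{p+q},\qquad g\colon B^{-q}\fuse X^{p+q}\to X^p.
\]
By associativity of the action, \(g\circ(1\fuse f)\) and \(f\circ(1\fuse g)\)
are isomorphisms. As \(B^{-q}\) is invertible, \(f\) is an isomorphism. Hence
\(X\cong B\fuse X^p\), and the \(B\)-submodules of \(X\) correspond to the
\(A\)-submodules of \(X^p\). Since \(X\) is finitely generated, so is \(X^p\).
Thus \(X^p\in\cC_A\), and \(X\) has finite length. Its contragredient has
finite length and charge spaces \((X^{p+q})'\), so it lies in \(\cD\).

If \(Y\cong B\fuse Y^{p'}\) is a second such object, then the product of \(X\)
and \(Y\) in \(\Rep^0B\) is \(B\fuse(X^p\fuse Y^{p'})\), which is finitely
generated. It is spanned by the coefficients of an intertwining operator, so
\(\fd\) acts semisimply on it. This proves (1).

For (2), note that \(L_1A_1\subset L_1B_1=0\). So \(A\) is self-contragredient
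and \(\cC_A\) is ribbon by Theorem~\ref{thm:mcrae}(1). Monoidal functors
preserve duals, so \(X\cong B\fuse X^p\) is rigid with dual
\(B\fuse(X^p)'\cong X'\). The twist \(e^{2\pi iL_0}\) of \(X\) is induced from
that of \(X^p\), and therefore it is compatible with duality.
\end{proof}

Now let \(V\) be as in Theorem~\ref{thm:criterion}. Choose a positive definite
even unimodular lattice \(L\) and a surjection \(\rho\colon L\to Q\). Put
\(L_\CC=L\otimes\CC\) and define the injection \(\rho^*\colon\fh\to L_\CC\) by
\((\rho^*h,\gamma)=(\rho\gamma)(h)\). We require that
\begin{equation}\label{eq:positive}
  \re\kappa(h,h)+(\rho^*h,\rho^*h)>0\qquad
  \text{for all }0\ne h\in\Hom(Q,\RR)\subset\fh.
\end{equation}
This can be arranged by starting with any surjection \(E_8^{\oplus r}\to Q\)
and taking the sum of \(m\gg0\) copies, which multiplies the second term by
\(m\).

Let \(V_L=\bigoplus_{\gamma\in L}\pi_\gamma\) be the lattice vertex operator
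algebra, where \(\pi_\gamma\) is the Fock space generated by \(e^\gamma\). Set
\[
  B=V\otimes V_L,\qquad \fd=\{h-\rho^*h\mid h\in\fh\},\qquad
  A=B^0=\bigoplus_{\gamma\in L}V^{\rho\gamma}\otimes\pi_\gamma.
\]
The vector \(\vac\otimes e^\gamma\) has \(\fd\)-charge \(-\rho\gamma\), so all
\(B^p\) are non-zero. The algebra \(A\) has the toral subspace
\(\fh_A=\fh\oplus L_\CC\).

\begin{prop}\label{prop:finite}
Let \(M\) be a generalised \(A\)-module generated by a finite-dimensional
subspace \(F\) that is stable under \(L_0\) and under all \(h_n\),
\(h\in\fh_A\), \(n\ge0\). Then \(M\) is grading-restricted, is
\(C_1\)-cofinite and has finite length. In particular, \(A\) is tame.
\end{prop}

We prove this in the next section. It implies the criterion as follows.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Every weak \(V_L\)-module is a direct sum of copies of \(V_L\) \cite{DLM2}. So
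every weak \(B\)-module has the form \(M\otimes V_L\), where the \(V\)-module
\(M\) is the common kernel of the \(u_{(n)}\), \(u\in V_L\), \(n\ge0\). By the
commutator formula an intertwining operator among \(B\)-modules restricts to
these kernels, and it equals the tensor product of its restriction with the
vertex operator of \(V_L\). Products and iterates of intertwining operators
restrict in the same way. By Proposition~\ref{prop:transfer}, it therefore
suffices to show that \(M\in\cW(V)\) if and only if \(M\otimes V_L\in\cD\).

If \(M\in\cW(V)\), then \(M\otimes V_L\) is finitely generated and \(\fd\) acts
semisimply on it. It is the sum of the finite-dimensional spaces
\[
  F=\Bigl(\bigoplus_{j\ge0}M^\lambda_{[\Delta-j]}\Bigr)\otimes
  \Bigl(\bigoplus_{j\le n}(V_L)_j\Bigr),
\]
and each of these generates an object of \(\cC_A\) by
Proposition~\ref{prop:finite}. Conversely, if \(X=M\otimes V_L\in\cD\), then
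\(M\) is finitely generated and \(\fh\) acts semisimply on it. Moreover
\(M^\lambda\otimes\vac\subset X^\lambda\in\cC_A\), so \(M\) is a weight module.
\end{proof}

\section{Finiteness for Proposition~\ref{prop:finite} via Zhu algebras}
\label{sec:finite}

We keep the notation of the previous section. Self-contragredience of \(V\) is
not used here. Fix vectors \(a^1,\dots,a^d\in V\), homogeneous of positive
conformal weights and of charges \(\alpha_i\), whose images generate \(R_V\).
Choose \(\eta_i\in L\) with \(\rho\eta_i=\alpha_i\). We filter \(V\) using
\(F=\CC\vac\).

\subsection{The \texorpdfstring{\(C_2\)}{C2}-algebra of \texorpdfstring{\(A\)}{A}}

\begin{lemma}\label{lem:truncate}
Let \(N\ge0\), let \(\lambda\in Q\) and put
\(I_N=\sum_i\sum_{n<-N}a^i_nV+\sum_{n\le-2}\fh_nV\).
\begin{enumerate}
\item \((I_N+\fh_{-1}V)\cap V^\lambda\) has finite codimension in \(V^\lambda\).
\item There is a constant \(c\) such that
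  \(G_pV\cap V^\lambda\cap V_q\subset I_N\) whenever \(q>p+c\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(\cP_N\) be the quotient of \(\cP\) by the \(\bar a^i_n\), \(n<-N\), and
the \(\bar h_n\), \(n\le-2\). It surjects onto \(\gr(V/I_N)\), and it is
generated by the finitely many \(\bar a^i_n\) with \(-N\le n<0\). Put
\(\cP_N'=\cP_N/(\bar\fh_{-1})\). Over \(\cP_N'\) we have \(\bar h(z)=0\) for
all \(h\in\fh\).

Consider a non-constant monomial \(\bar a^{i_1}_{n_1}\cdots\bar a^{i_s}_{n_s}\)
of charge zero. By (H1) and Lemma~\ref{lem:symbols}, the product
\(\bar a^{i_1}(z)\cdots\bar a^{i_s}(z)\) is nilpotent in \(\cP_N'[z]\). Modulo
any prime ideal of \(\cP_N'\) one of its factors therefore vanishes, and with
it the monomial. So the monomial is nilpotent in \(\cP_N'\). By Gordan's lemma,
the charge zero subalgebra of \(\cP_N'\) is generated by finitely many such
monomials, and every charge space is a finite module over it. Hence the charge
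spaces of \(\cP_N'\) are finite-dimensional, which proves (1).

By the graded Nakayama lemma, the charge \(\lambda\) part of \(\cP_N\) is
generated over \(S(\bar\fh_{-1})\) by finitely many homogeneous elements. The
\(\bar h_{-1}\) have conformal weight \(1\) and filtration degree \(1\). So on
this part the conformal weight exceeds the filtration degree by at most a
constant \(c\). Now (2) follows by induction on \(p\).
\end{proof}

We shall use the following formula for the vertex operators of \(A\). If
\(a\in V^{\rho\eta}\) and \(v\in V^{\rho(\gamma-\eta)}\), then
\begin{equation}\label{eq:lattice}
  Y(a\otimes e^\eta,z)(v\otimes e^{\gamma-\eta})
  =\pm z^{(\eta,\gamma-\eta)}\,Y(a,z)v\otimes
  \exp\Bigl(\sum_{n>0}\frac{\eta_{-n}}{n}z^n\Bigr)e^\gamma.
\end{equation}

\begin{lemma}\label{lem:RA}
\(R_A\) is a finitely generated \(S(\fh_A)\)-module.
\end{lemma}

\begin{proof}
It suffices to show that \(K=C_2(A)+(\fh_A)_{-1}A\) has finite codimension.
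This space contains \(h_nA\) for all \(h\in\fh_A\) and \(n<0\). Hence \(A/K\)
is the direct sum of the spaces \(V^{\rho\gamma}/K_\gamma\), where
\(K_\gamma=\{v\in V^{\rho\gamma}\mid v\otimes e^\gamma\in K\}\). The
coefficients of the positive powers of \(z\) in \eqref{eq:lattice} lie in
\(C_2(A)\), so
\begin{equation}\label{eq:Kgamma}
  a_{(n)}v\in K_\gamma\qquad\text{for }n\le(\eta,\gamma)-(\eta,\eta)-2.
\end{equation}
Thus \(K_\gamma\) contains \((I_N+\fh_{-1}V)\cap V^{\rho\gamma}\) for some
\(N\) depending on \(\gamma\). It has finite codimension by
Lemma~\ref{lem:truncate}(1). It remains to prove that
\(K_\gamma=V^{\rho\gamma}\) when \(|\gamma|\) is large.

Let \(\beta_1,\dots,\beta_t\) be a basis of \(\ker\rho\) and let \(\Gamma\) be
the finite set of all \(\eta_i\) and \(\pm\beta_j\). The space
\(\gr V^{\rho\gamma}\) is spanned by the symbols of monomials
\(a^{i_1}_{(n_1)}\cdots a^{i_s}_{(n_s)}\vac\) with all \(n_j<0\). For such a
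monomial, \(\gamma-\sum_j\eta_{i_j}\in\ker\rho\). So \(\gamma\) lies in the
cone spanned by the \(\eta_{i_j}\) and the \(\pm\beta_j\). By Carath\'eodory's
theorem, \(\gamma=\sum c_\eta\eta\) with \(c_\eta\ge0\), where \(\eta\) runs
over a linearly independent subset of these vectors. Then
\(\sum c_\eta\le C|\gamma|\), with \(C\) depending only on \(\Gamma\). Pairing
with \(\gamma\) shows that one of these vectors satisfies
\((\eta,\gamma)\ge|\gamma|/C\). For \(|\gamma|\) large in terms of \(\Gamma\),
this gives \((\eta,\gamma)\ge(\eta,\eta)+1\).

If \(\eta=\pm\beta_j\), then \eqref{eq:Kgamma} with \(a=\vac\) and \(n=-1\)
gives \(K_\gamma=V^{\rho\gamma}\). If \(\eta=\eta_{i_j}\), we move
\(a^{i_j}_{(n_j)}\) to the left of the monomial. By \eqref{eq:Kgamma}, the
monomial lies in \(K_\gamma\) up to terms of lower filtration degree. Induction
on this degree completes the proof.
\end{proof}

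\subsection{The conformal vector}

We write the elements of \(\fh_A^*\) as pairs
\((\mu,\zeta)\in\fh^*\times L_\CC\). There is a unique decomposition
\(\zeta=\rho^*\ell+\zeta^\perp\) with \(\ell\in\fh\) and
\(\zeta^\perp\in\ker\rho\otimes\CC\). Define \(q\in S^2(\fh_A)\) by
\[
  q(\mu,\zeta)=-\mu(\ell)-\tfrac12\kappa(\ell,\ell)
  +\tfrac12(\rho^*\ell,\rho^*\ell)-(\zeta^\perp,\zeta^\perp).
\]
The \(\fh_A\)-charges of \(A\) have the form \((\rho\gamma,\gamma)\) with
\(\gamma\in L\). For these, \(\ell\) is real and
\((\rho\gamma)(\ell)=(\rho^*\ell,\rho^*\ell)\). So \eqref{eq:positive} gives a
constant \(c_0>0\) such that
\begin{equation}\label{eq:negative}
  \re q(\rho\gamma,\gamma)
  =-\tfrac12\bigl(\re\kappa(\ell,\ell)+(\rho^*\ell,\rho^*\ell)\bigr)
  -(\gamma^\perp,\gamma^\perp)\le-c_0|\gamma|^2.
\end{equation}

\begin{lemma}\label{lem:nilpotent}
Let \(\omega_A\) be the conformal vector of \(A\). Then \(\omega_A-q\) is
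nilpotent in \(R_A\).
\end{lemma}

\begin{proof}
Let \(\chi\colon R_A\to\CC\) be an algebra homomorphism, with restriction
\((\mu,\zeta)\) to \(\fh_A\). Since \(R_A\) is finitely generated, it suffices
to show that \(\chi(\omega_A)=q(\mu,\zeta)\). View \(\chi\) as a functional on
\(A\). Then \(\chi(Y(u,z)w)\) is a polynomial in \(z^{-1}\) with constant term
\(\chi(u)\chi(w)\).

Define \(\phi(v)=\chi(v\otimes\vac)\) for \(v\in V^0\), and extend \(\phi\) by
zero to the other charge spaces of \(V\). Applying \(\chi\) to
\eqref{eq:lattice} with \(\gamma=0\) gives
\begin{equation}\label{eq:phi}
  e^{z(\zeta,\eta)}\phi(Y(a,z)v)\in z^{(\eta,\eta)}\CC[z^{-1}]
  \qquad\text{for }a\in V^{\rho\eta},\ v\in V.
\end{equation}
Taking \(a=v=\vac\) shows that \((\zeta,\eta)=0\) for all \(\eta\in\ker\rho\).
Hence \(\zeta=\rho^*\ell\) and \((\zeta,\eta)=(\rho\eta)(\ell)\).

We now remove the exponential in \eqref{eq:phi}. The operator \(\ell_1\) is
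locally nilpotent on \(V\), preserves charges and satisfies
\([\ell_1,Y(a,z)]=Y((z\ell_0+\ell_1)a,z)\). So the functional
\(\psi=\phi\circ e^{\ell_1}\) satisfies
\[
  \psi(Y(a,z)v)=e^{z(\zeta,\eta)}\phi\bigl(Y(e^{\ell_1}a,z)e^{\ell_1}v\bigr)
  \in z^{(\eta,\eta)}\CC[z^{-1}].
\]
When \(a\in V^0\) we may take \(\eta=0\), and the constant term is then
\(\psi(a)\psi(v)\). It follows that \(\psi(I_N)=0\) for some \(N\), and that
\(\psi(L_{-2}^n\vac)=\psi(\omega)^n\), where \(\omega\) and \(L_{-2}\) refer to
\(V\).

By (H2) and Lemma~\ref{lem:symbols}, \(\bar\omega(z)^p=0\) for some \(p\). The
lowest coefficient gives \(\bar L_{-2}^{\,p}=0\). So the vector
\(L_{-2}^{pn}\vac\), of conformal weight \(2pn\), lies in \(G_{(2p-1)n}V\). By
Lemma~\ref{lem:truncate}(2) it lies in \(I_N\) for large \(n\), and hence
\(\psi(\omega)=0\). Since
\(e^{\ell_1}\omega=\omega+\ell+\frac12\kappa(\ell,\ell)\vac\), this means that
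\[
  \chi(\omega\otimes\vac)=-\mu(\ell)-\tfrac12\kappa(\ell,\ell).
\]
The conformal vector of \(V_L\) contributes \(\frac12(\zeta,\zeta)\), and the
sum of the two is \(q(\mu,\zeta)\).
\end{proof}

\subsection{Modules over \texorpdfstring{\(A\)}{A}}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
We filter \(M\) using \(F\). By Lemma~\ref{lem:symbols}, \(\bar h(z)\) is
divisible by \(z\) for all \(h\in\fh_A\). Choose finitely many homogeneous
vectors \(u^j\in A\) of positive weight that generate \(R_A\). By
Lemma~\ref{lem:RA}, each \(u^j\) satisfies a homogeneous monic equation over
\(S(\fh_A)\) in \(R_A\). Modulo any prime ideal of \(\cP\), the series
\(\bar u^j(z)\) therefore vanishes to order at least \(\wt u^j\) at \(z=0\). So
the symbols \(\bar u^j_n\) with \(n>-\wt u^j\) are nilpotent. Only finitely
many of them are non-zero, so they generate a finite-dimensional algebra
\(\cP_0\), and
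\[
  \gr M=\CC[\bar u^j_n\mid n\le-\wt u^j]\,\cP_0F.
\]
The modes \(u^j_n\) with \(n\le-\wt u^j\) raise conformal weights by \(-n>0\)
and map \(M\) into \(C_1(M)\). Hence \(M\) is grading-restricted and
\(C_1\)-cofinite.

To bound the length, let \(Z\) be the Zhu algebra of \(A\), filtered by
conformal weight. Then \(\gr Z\) is a quotient of \(R_A\) \cite{ALY}. So there
are \(b_1,\dots,b_s\in Z\), of degrees \(d_j\), such that
\(Z_{\le n}=\sum_jS^{\le n-d_j}(\fh_A)b_j\) for all \(n\). The element
\(y=[\omega_A]-q\) commutes with \(S(\fh_A)\), and \(y^p\in Z_{\le2p-1}\) for
some \(p\) by Lemma~\ref{lem:nilpotent}. Thus \(y^pb_j=\sum_lf_{jl}b_l\), where
\(f_{jl}\in S(\fh_A)\) has degree at most \(2p-1+d_j-d_l\). The determinant of
\((y^p\delta_{jl}-f_{jl})\) annihilates every \(b_j\), and so
\begin{equation}\label{eq:CH}
  y^{ps}+\sum_{i=1}^sc_i\,y^{p(s-i)}=0,\qquad
  c_i\in S(\fh_A),\quad\deg c_i\le(2p-1)i.
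\end{equation}

Take a simple subquotient of \(M\). Its top space contains a simultaneous
eigenvector of \(\fh_A\) and \(L_0\), with eigenvalues \(\nu\) and \(\Delta\),
say. By \eqref{eq:CH},
\[
  |\Delta-q(\nu)|\le C(1+|\nu|)^{2-1/p},
\]
where \(C\) depends only on \(A\). As \(M\) is finitely generated, \(\nu\) lies
in a fixed finite union of cosets of the lattice
\(\{(\rho\gamma,\gamma)\mid\gamma\in L\}\). By \eqref{eq:negative},
\(\re\Delta\to-\infty\) as \(|\nu|\to\infty\). The conformal weights of \(M\)
are bounded below, so only finitely many \(\nu\) occur, and therefore only
finitely many \(\Delta\). Every non-zero subquotient of \(M\) has a simple
subquotient. Hence the length of \(M\) is at most the sum of
\(\dim M_{[\Delta]}\) over these finitely many \(\Delta\).

Finally, every finitely generated grading-restricted module has a generating
subspace \(F\) as in the proposition, so \(A\) is tame.
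\end{proof}

\section{Rigidity}
\label{sec:rigid}

\subsection{Affine vertex operator algebras}

\begin{theorem}\label{thm:positive}
Statement \textup{(2)} of the Main Theorem holds in each of the cases
\textup{(a)--(e)}.
\end{theorem}

\begin{proof}
Case (a) follows from \cite{DLM2,Hu}. In the remaining cases \(V=L_k(\fg)\) is
simple and self-contragredient, and \(R_V\) is a quotient of \(S(\fg)\).

In cases (b), (c) and (d) with \(k\notin\ZZ_{\ge0}\), the level is admissible,
with denominator \(2\) in (c) and (d). Arakawa's computation of associated
varieties \cite{Ar} shows that \(X_V\) is the closure of the minimal nilpotent
orbit. It consists of the elements of \(\fg\) of rank at most \(1\) in the
defining representation. The quadratic Casimir vanishes on \(X_V\), which gives
(H2). For \(\fsl(n)\), the charge zero functions are generated by the cycles
\(x_{i_1i_2}x_{i_2i_3}\cdots x_{i_si_1}\) of matrix entries. On matrices of
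rank at most \(1\), such a cycle equals \(x_{i_1i_1}\cdots x_{i_si_s}\). For
\(\fsp(2n)\) we have \(X_V=\CC^{2n}/\{\pm1\}\). In Darboux coordinates
\(p_i,q_i\), the charge zero functions are generated by the products
\(p_iq_i\), which span \(\fh\). So (H1) holds in both cases, and
Theorem~\ref{thm:criterion} applies.

In case (e) we apply Proposition~\ref{prop:transfer} with \(B=V\) and
\(\fd=\fh\). By Adamovi\'c and Per\v se \cite{AP}, \(V\) is the commutant of
the total charge current in \(n\) copies of the \(\beta\gamma\) system. The
commutant of the charge current in a single copy is the singlet algebra
\(\mathcal M\) of central charge \(-2\) \cite{Wa}. Hence
\(V^0\cong\mathcal M^{\otimes n}\otimes\pi^{\otimes(n-1)}\), where \(\pi\) is
the rank \(1\) Heisenberg algebra. If \(V^0\) is tame, then each charge space
of a weight module is a union of objects of \(\cC_{V^0}\), and so
\(\cD=\cW(V)\) by Proposition~\ref{prop:transfer}(1). It therefore suffices to
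prove that \(V^0\) is tame.

The algebra \(\pi\) is tame, because its grading-restricted generalised modules
are tensor products of a Fock space with a space of highest weight vectors. The
algebra \(R_{\mathcal M}\) is generated by \(\omega\) and a vector \(W\) of
weight \(3\), which satisfy \(W^2=c\,\omega^3\) with \(c\ne0\) \cite{Wa}. Let
\(M\) be a finitely generated grading-restricted \(\mathcal M\)-module, and
choose \(F\) stable under all modes \(v_n\), \(n\ge0\). Then
\(\gr(M/C_1(M))\) is a finite module over
\(\CC[\bar L_{-1},\bar W_{-1},\bar W_{-2}]\), on which
\[
  (\bar W_{-1}z+\bar W_{-2}z^2)^2=c\,(\bar L_{-1}z)^3.
\]
So all three symbols act nilpotently, and \(M\) is \(C_1\)-cofinite. Every
\(C_1\)-cofinite \(\mathcal M\)-module has finite length \cite{CMY2}, so
\(\mathcal M\) is tame.

Finally, a tensor product \(A_1\otimes A_2\) of tame algebras is tame. Indeed,
a finitely generated grading-restricted module is generated by finitely many
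simultaneous generalised eigenvectors \(m\) of the two operators \(L_0\). The
\(A_i\)-module \(M_i\) generated by \(m\) is grading-restricted, and the
\(A_1\otimes A_2\)-module generated by \(m\) is a quotient of
\(M_1\otimes M_2\). The latter is \(C_1\)-cofinite and has finite length.
\end{proof}

\subsection{Subregular \texorpdfstring{\(W\)}{W}-algebras}
\label{sec:subregular}

This subsection is not needed for the Main Theorem. Some subregular
\(W\)-algebras have half-integral conformal weights, and shifting the conformal
vector to remove these destroys self-contragredience. We therefore first weaken
that hypothesis.

\begin{theorem}\label{thm:shifted}
In Theorem~\ref{thm:criterion}, replace self-contragredience by the assumption
that \((L_1-\xi_1)V_1=0\) for some \(\xi\in\Hom(Q,\ZZ)\subset\fh\). Then
\(\cW(V)\) is a rigid vertex tensor category whose objects have finite length.
\end{theorem}

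\begin{proof}
Self-contragredience was used only in Proposition~\ref{prop:transfer}(2), so it
remains to show that \(\cD\) is rigid. Let \(\sigma\) be the spectral flow of
\(A\)- and \(B\)-modules defined by Li's operator \(\Delta(\xi,z)\) \cite{Li2}.
It adds \(\xi_n\) to \(L_n\), up to a constant when \(n=0\). It shifts the zero
modes of \(\fh_A\) by constants and leaves their other modes unchanged. By
Proposition~\ref{prop:finite}, \(\sigma^{\pm1}\) preserve \(\cC_A\) and
\(\cD\). The operator \(\Delta(\xi,z)\) also identifies the intertwining
operators of types \(\binom{W_3}{W_1\ W_2}\) and
\(\binom{\sigma W_3}{W_1\ \sigma W_2}\).

The space \(A_1\) is spanned by \(V^0\cap V_1\), \(L_\CC\) and vectors
\(e^\beta\), so \((L_1-\xi_1)A_1=0\). Equivalently, the vector of \(A'\) dual
to \(\vac\) is annihilated by \(L_{-1}+\xi_{-1}\). So the simple module
\(\sigma(A')\) has a non-zero vector annihilated by \(L_{-1}\), and is
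isomorphic to \(A\) \cite{Li1}. Therefore
\[
  \Hom(Y\fuse W,A)\cong\Hom(Y\fuse\sigma^{-1}W,A')\cong\Hom(Y,DW),
  \qquad DW=(\sigma^{-1}W)'.
\]
A non-zero morphism \(P\to A\) is surjective, so it induces a non-zero map from
\(P/C_1(P)\) to \(A/C_1(A)=\CC\). Thus \(\dim\Hom(P,A)\le\dim P/C_1(P)\), and
the right-hand side is submultiplicative under fusion \cite{Mi}. By
Theorem~\ref{thm:mcrae}(2), \(\cC_A\) is rigid. If \(X\cong B\fuse X^p\) lies
in \(\cD\), then \((\sigma^{-1}X)'\in\cD\) has \(D(X^p)\) as a charge space. It
is therefore isomorphic to \(B\fuse D(X^p)\), which is dual to \(X\).
\end{proof}

\begin{cor}
Let \(\fg=\fsl(n)\), \(n\ge3\), or \(\fg=\fso(2n+1)\), \(n\ge2\). Let \(f\) be
a subregular nilpotent element and let \(k\) be an admissible level with
\(f\in X_{L_k(\fg)}\). Then the weight modules over the simple \(W\)-algebra
\(W_k(\fg,f)\), with respect to its Heisenberg current, form a rigid vertex
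tensor category. It is ribbon for \(\fsl(n)\) with \(n\) even and for
\(\fso(2n+1)\).
\end{cor}

\begin{proof}
With the Dynkin grading, \(V=W_k(\fg,f)\) is strongly generated by a primary
current \(J\), two fields \(G^\pm\) of charges \(\pm1\), and finitely many
neutral fields of integral weights at least \(2\) \cite{KW}. The weight of
\(G^\pm\) is \(\frac n2\) for \(\fsl(n)\) and \(n\) for \(\fso(2n+1)\).

By \cite{Ar}, \(X_V\) lies in the intersection of the Slodowy slice at \(f\)
with the nilpotent cone. This is a Kleinian surface \(G^+G^-=cJ^m\), with
\(c\ne0\), on which \(J\) and \(G^\pm\) are coordinates \cite{Sl}. Its charge
zero functions are polynomials in \(J\), which gives (H1). Since \(X_V\) has
finitely many symplectic leaves, (H2) holds by \cite{AK}.

If \(G^\pm\) have integral weight, then Theorem~\ref{thm:criterion} applies.
Otherwise we replace \(\omega\) by \(\omega+\frac12L_{-1}J\), which does not
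change the weight modules. The weights of \(G^\pm\) become \(\frac{n\mp1}2\)
and \(L_1\) becomes \(L_1-J_1\). So Theorem~\ref{thm:shifted} applies with
\(\xi=-J\).
\end{proof}

\section{Obstructions to associativity via localisation}
\label{sec:obstruction}

In this section \(V=L_k(\fg)\) with \(k\notin\ZZ_{\ge0}\) and \(k\ne-h^\vee\).
For a positive root \(\alpha\) we write \(e_\alpha,f_\alpha\) for root vectors
of \(\pm\alpha\). Let \(\theta\) be the highest root and put \(e=e_\theta\),
\(f=f_\theta\), normalised by \((e,f)=1\). A root vector of \(\fg\), or a mode
of one, acts locally nilpotently in the adjoint representation. So the vectors
of a module that are annihilated by one of its powers form a submodule. In
particular, it acts on a simple module either injectively or locally
nilpotently.

\subsection{Localising the vacuum module}

The operators \(E=e_{-1}\), \(f_1\) and \(\theta^\vee_0-k\) form an
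\(\fsl(2)\)-triple. If \(f_1w=0\) and \(\theta^\vee_0w=jw\), then
\begin{equation}\label{eq:sl2}
  f_1E^sw=s(k-j-s+1)E^{s-1}w.
\end{equation}
Taking \(w=\vac\) shows that \(E^s\vac\ne0\) for all \(s\ge0\), so \(E\) acts
injectively on \(V\). Let \(U=V[E^{-1}]\supset V\) be the Ore localisation. For
\(x\in U(\hat\fg)\), the expression \(E^{-s}xE^s\) is a polynomial in \(s\).
Following \cite{Ma}, this defines a smooth \(\hat\fg\)-module \(E^sU\) for
every \(s\in\CC\), in which \eqref{eq:sl2} still holds. For \(\fsl(2)\) at
admissible level, \(U\) is the module underlying Adamovi\'c's half-lattice
realisation \cite{Ad}.

\begin{lemma}\label{lem:local}\leavevmode
\begin{enumerate}
\item \(E^sU\) is a \(V\)-module for every \(s\in\CC\).
\item \(U\) is a weight module.
\item \(U\) is a vertex algebra, with subalgebra \(V\) and translation operator
  \(L_{-1}\).
\end{enumerate}
\end{lemma}

\begin{proof}
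(1) Let \(x\) be a mode of a vector in the maximal ideal of the universal
affine vertex algebra, and let \(v\in V\). Then \(E^{-s}xE^sv\in U\) is a
polynomial in \(s\). It vanishes for \(s\in\ZZ_{\ge0}\), and hence for all
\(s\).

(2) Grade \(U\) by \(D=L_0-\frac12\theta^\vee_0\). Among the negative modes of
a Cartan--Weyl basis of \(\fg\), the mode \(E\) has degree \(0\) and all others
have degree at least \(\frac12\), with finitely many in each degree. So
\(D\ge0\) on \(U\), and each eigenspace of \(D\) is a finite
\(\CC[E^{\pm1}]\)-module. This gives the required conditions on the homogeneous
spaces. The vectors \(E^{-s}\vac\), \(s\ge0\), generate \(U\). By
\eqref{eq:sl2}, a single one of them with \(s\gg0\) does so.

(3) The modes of \(e(z)\) commute, and \(e_n\) lowers \(D\) by \(n+1\). So a
given \(u\in U\) is annihilated by \(e_n\) for \(n\gg0\), and by all
sufficiently long products of the \(e_n\), \(n\ge0\). Therefore
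\[
  e(z)^s=E^s\sum_{j\ge0}\binom sj\bigl(E^{-1}e(z)-1\bigr)^j,\qquad s\in\ZZ,
\]
is a well-defined field on \(U\), and the coefficients of \(E^{-s}e(z)^su\) are
polynomials in \(s\). For \(s\ge0\), this field is the vertex operator of
\(E^s\vac\in V\). Since \(D\ge0\), we have \(a_nE^s\vac=0\) for \(a\in\fg\) and
\(n\ge2\). Hence, for \(s\ge0\),
\[
  (z-w)^2[a(w),e(z)^s]=0,\qquad[L_{-1},e(z)^s]=\partial_ze(z)^s.
\]
After multiplication by \(E^{-s}\), the coefficients of these identities,
applied to \(u\), are polynomials in \(s\). So they also hold for \(s=-1\). The
field \(e(z)^{-1}\) commutes with itself, and
\(e(z)^{-1}E^{-s}\vac=E^{-s-1}\vac+O(z)\). Thus the fields \(a(z)\) and
\(e(z)^{-1}\) satisfy the hypotheses of the existence theorem
\cite[Thm 4.5]{Kac}.
\end{proof}

Let \(L(\lambda)\) be the simple \(\fg\)-module of highest weight \(\lambda\).
Let \(\hat L(\lambda)\) be the simple highest weight \(\hat\fg\)-module of
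level \(k\) with top space \(L(\lambda)\). Let \(\Sigma\) be the set of simple
roots that are not orthogonal to \(\theta\).

\begin{lemma}\label{lem:hw}
Let \(\fg\ne\fsl(2)\). Then \(\hat L((k+1)\theta)\in\cW(V)\). If \(k=-1\), then
also \(\hat L(-\alpha)\in\cW(V)\) for every \(\alpha\in\Sigma\).
\end{lemma}

\begin{proof}
It suffices to find highest weight vectors of these weights in \(V\)-modules.
The zero modes of the simple root vectors \(e_\beta\) commute with \(E\). So
they annihilate \(E^{k+1}\vac\in E^{k+1}U\), and so does \(f_1\), by
\eqref{eq:sl2}. This vector has charge \((k+1)\theta\).

Now let \(k=-1\) and consider \(v=E^{-1}(e_{\theta-\alpha})_{-1}\vac\in U\). It
has charge \(-\alpha\) and conformal weight \(0\), so \(v\notin V\). Equation
\eqref{eq:sl2} with \(j=1\) and \(s=-1\) gives \(f_1v=0\). For a simple root
\(\beta\ne\alpha\), the sum \(\theta-\alpha+\beta\) is not a root, so
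\((e_\beta)_0v=0\). Finally \((e_\alpha)_0v\in\CC\vac\). Hence \(v\) is a
highest weight vector in \(U/V\).
\end{proof}

\subsection{A consequence of associativity}

\begin{prop}\label{prop:closure}
Assume statement \textup{(1)} of the Main Theorem. Let
\(N=\hat L(\lambda)\in\cW(V)\), and suppose that \(f\) acts injectively on
\(L(\lambda)\). Then the \(\fg\)-module \(L(\lambda)[f^{-1}]\) has
finite-dimensional weight spaces.
\end{prop}

\begin{proof}
By the Chevalley involution, Lemma~\ref{lem:local} also holds for
\(U=V[f_{-1}^{-1}]\), and we use this algebra here. Let \(\iota\colon V\to U\)
be the inclusion and put \(P=U\fuse N\).

We first show that \(P\ne0\). The finitely generated module \(U\) has a simple
quotient \(S\). If \(P=0\), then \(S\fuse N=0\), and so
\((S'\fuse S)\fuse N\cong S'\fuse(S\fuse N)=0\). This is impossible, because
\((S'\fuse S)\fuse N\) surjects onto \(V\fuse N\cong N\).

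Next we show that \(j=\iota\fuse1\colon N\cong V\fuse N\to P\) is injective.
The vertex operator of \(U\) defines a morphism \(m\colon U\fuse U\to U\), and
\(m\circ(1\fuse\iota)\) is the unit isomorphism by skew-symmetry. By naturality
of the associativity isomorphism, the composition
\[
  U\fuse(V\fuse N)\xrightarrow{\,1\fuse j\,}U\fuse(U\fuse N)
  \cong(U\fuse U)\fuse N\xrightarrow{\,m\fuse1\,}U\fuse N
\]
is an isomorphism. So \(j\ne0\), and \(j\) is injective because \(N\) is
simple.

Let \(\cY\) be the canonical intertwining operator of type
\(\binom{P}{U\ N}\), so that \(\cY(\vac,z)=j\). Let \(w\ne0\) lie in the top
space \(L(\lambda)\) and put \(u^s=f_{-1}^{-s}\vac\). Since \(f_nu^s=0\) for
\(n\ge0\), all modes \(f_n\) commute with \(\cY(u^s,z)\). Also \(f_nw=0\) for
\(n>0\). The formula for normally ordered products therefore gives
\(\cY(u^{s-1},z)w=\sum_{n\le0}f_nz^{-n-1}\cY(u^s,z)w\), and hence
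\begin{equation}\label{eq:divide}
  (f_0+f_{-1}z+f_{-2}z^2+\cdots)^s\,\cY(u^s,z)w=z^sj(w).
\end{equation}

Let \(\bar P\) be the quotient of \(P\) by the submodule of vectors annihilated
by a power of \(f_0\). Then \(f_0\) is injective on \(\bar P\). It is also
injective on \(N\), so \(j\) embeds \(N\) into \(\bar P\). Keep only the terms
of \eqref{eq:divide} with integral powers of \(z\) and no logarithms, and
project to \(\bar P\). By lower truncation, this replaces \(\cY(u^s,z)w\) by a
non-zero series in \(\bar P((z))\). Its lowest coefficient \(p\) satisfies
\(f_0^sp\ne0\), so \(f_0^sp=j(w)\). Thus \(j(w)\) is divisible in \(\bar P\) by
every power of \(f_0\). Consequently \(j\) extends to an embedding of
\(L(\lambda)[f^{-1}]\) into a single generalised \(L_0\)-eigenspace of the
weight module \(\bar P\).
\end{proof}

\begin{lemma}\label{lem:infinite}
Let \(\fg\ne\fsl(2),\fsl(3)\). Suppose that, for simple roots \(\beta\), we
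have \(\lambda(\beta^\vee)\in\ZZ_{\ge0}\) if and only if \(\beta\notin\Sigma\).
Then \(f\) acts injectively on \(L(\lambda)\), and \(L(\lambda)[f^{-1}]\) has an
infinite-dimensional weight space.
\end{lemma}

\begin{proof}
Let \(\fl\) be the semisimple subalgebra whose simple roots are those
orthogonal to \(\theta\), and let \(W_\fl\) be its Weyl group. It commutes with
\(f\) and acts locally finitely on \(L(\lambda)\). By our assumption on
\(\fg\), there are adjacent simple roots \(\alpha\in\Sigma\) and
\(\nu\notin\Sigma\).

The vectors \(f_\beta\), \(\beta\in\Sigma\), act injectively on \(L(\lambda)\),
and hence so do their \(W_\fl\)-conjugates. The longest elements of the Weyl
groups of \(\fg\) and \(\fl\) are related by \(w_0=w_0^\fl s_\theta\), and
\(s_\theta\alpha=\alpha-\theta\). So
\(w_0^\fl(\theta-\alpha)=-w_0\alpha\in\Sigma\), and \(f_{\theta-\alpha}\) acts
injectively too. If \(f\) acted locally nilpotently, then a lift of
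\(s_\theta\) would act on \(L(\lambda)\). It would conjugate \(f_\alpha\) to a
multiple of the locally nilpotent operator \(e_{\theta-\alpha}\), which is
impossible. So \(f\) acts injectively.

Suppose that \(Z=L(\lambda)[f^{-1}]\) has finite-dimensional weight spaces. The
operators \(f_\alpha\) and \(f_{\theta-\alpha}\) commute with \(f\), so they
are injective on \(Z\). Then \(f_\alpha f_{\theta-\alpha}f^{-1}\) is injective
and preserves weights, so it is bijective. Hence \(f_\alpha\) is bijective, and
the set of weights of \(Z\) is invariant under translation by \(\alpha\). This
set is also invariant under \(s_\nu\), and therefore under translation by
\(s_\nu\alpha-\alpha\), which is a non-zero multiple of \(\nu\). So for any
weight \(\mu\) of \(Z\), the space \(\bigoplus_{n\in\ZZ}Z^{\mu+n\nu}\) is
infinite-dimensional. On the other hand, it is a locally finite module with
finite-dimensional weight spaces over the copy of \(\fsl(2)\) attached to
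\(\nu\). Each of its simple summands has \(0\) or \(1\) as a weight, so it is
finite-dimensional. This is a contradiction.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of the Main Theorem]
Clearly (2) implies (1), and (3) implies (2) by Theorem~\ref{thm:positive}.
Suppose that \((\fg,k)\) is not in the list (3). We show that (1) fails.

\emph{The case \(\fg\ne\fsl(2),\fsl(3)\).} For \(\alpha\in\Sigma\), the number
\(\theta(\alpha^\vee)\) is \(2\) in type \(C\) and \(1\) otherwise. If
\(k\ne-1\), it follows that \(\lambda=(k+1)\theta\) satisfies the hypothesis of
Lemma~\ref{lem:infinite}. If \(k=-1\), then \(\fg\) is not of type \(A\). So
\(\Sigma\) consists of a single root \(\alpha\), and \(\lambda=-\alpha\)
satisfies that hypothesis. In both cases \(\hat L(\lambda)\in\cW(V)\) by
Lemma~\ref{lem:hw}, and (1) fails by Proposition~\ref{prop:closure}.

\emph{The case \(\fg=\fsl(3)\).} Here \(2k+4\notin\ZZ_{>0}\). For
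\(\lambda=(k+1)\theta\), the sum of \(\lambda\) and the Weyl vector takes the
values \(k+2\), \(k+2\) and \(2k+4\) on the positive coroots. None of these is
a positive integer, so \(L(\lambda)\) is a Verma module. Let \(v\) be its
highest weight vector. The vectors \(f_{\alpha_1}^nf_{\alpha_2}^nf^{-n}v\),
\(n\ge0\), are linearly independent in \(L(\lambda)[f^{-1}]\) and all have
weight \(\lambda\). Again (1) fails by Lemma~\ref{lem:hw} and
Proposition~\ref{prop:closure}.

\emph{The case \(\fg=\fsl(2)\).} As \(k\) is not admissible, \(V\) is the
universal affine vertex operator algebra \cite{GK}. Identify weights with
complex numbers, and choose \(\lambda_1,\lambda_2\) so that \(\lambda_1\),
\(\lambda_2\) and \(\lambda=\lambda_1+\lambda_2\) avoid a suitable countable
set. Then the affine Verma modules of highest weights \(\lambda_1\),
\(\lambda_2\) and \(\lambda-2n\), \(n\ge0\), are simple, and their lowest
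conformal weights
\[
  \Delta_n=\frac{(\lambda-2n)(\lambda-2n+2)}{4(k+2)}
\]
in the last family are pairwise incongruent modulo \(\ZZ\). Intertwining
operators among three such modules are in bijection with \(\fg\)-homomorphisms
from the tensor product of the first two top spaces to the third
\cite{FZ,Li3,Mc1}. Since
\(L(\lambda_1)\otimes L(\lambda_2)\cong\bigoplus_{n\ge0}L(\lambda-2n)\), a
fusion product \(\hat L(\lambda_1)\fuse\hat L(\lambda_2)\) would surject onto
every \(\hat L(\lambda-2n)\). But the conformal weights of a finitely generated
module lie in finitely many cosets of \(\ZZ\). So this fusion product does not
exist in \(\cW(V)\).
\end{proof}

\begin{remark}
In \cite{NORW} the charges are required to be real. For real \(k\), the Main
Theorem also holds with this convention. Modules with real charges are closed
under fusion and contragredients, and all modules used in this section can be
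chosen with real charges.
\end{remark}

\end{document}
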